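# Optimal regularity in the Weyl problem with nonnegative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a smooth metric on $S^2$ with Gauss curvature $K\ge0$. If $K$ vanishes to order at most $2m$ along every geodesic, then $g$ has an isometric embedding in $\mathbb R^3$ of class $C^{2,1/m}$, and this exponent is sharp. Every real-analytic metric with $K\geq0$ has a $C^{2,\alpha}$ isometric embedding for some $\alpha>0$. In contrast, there is a smooth metric, with $K>0$ except at one point, that has no $C^2$ isometric immersion in $\mathbb R^3$.

## 1. Introduction

Let $g$ be a smooth metric on $S^2$ with $K\ge0$. Guan–Li [GL] and Hong–Zuily [HZ] proved that $g$ has a $C^{1,1}$ isometric embedding $X$ onto a closed convex surface in $\mathbb R^3$. By Pogorelov's theorem, $X$ is unique up to isometries of $\mathbb R^3$. We call it the *Weyl embedding*. Guan and Li asked under what conditions it is $C^{2,\alpha}$, or even $C^{2,1}$.

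**Previous results.**

- Daskalopoulos–Savin [DS] proved $C^{2,\delta}$ regularity for $\det D^2u=|x|^\gamma a(x)$ in the plane, where $\gamma>0$ and $a$ is positive and Hölder continuous.
- Guan–Sawyer [GS] proved smoothness when $K$ is comparable to a power of the distance near each zero, assuming a positive lower bound for the mean curvature.
- Jiang [J] obtained $C^{2,1}$ regularity assuming that the metric is $C^4$ in the graph coordinates of $X$.
- The best result under intrinsic hypotheses is due to Li–Su [LS, Theorem 1.1]. Using [DS] and [GS], they proved that $X\in C^{2,1}$ if $\operatorname{Hess}K$ is positive definite at every zero of $K$.
- There are analytic metrics whose Weyl embedding is $C^{2,1}$ but not $C^3$ [BS, I]. Pogorelov's example without a $C^2$ immersion [P2] is a metric of class $C^{2,1}$ only.

To my knowledge, no smooth metric was known whose Weyl embedding fails to be $C^{2,1}$.

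**New results.** Say that $K$ has *type at most $2m$* if, for every unit-speed geodesic $\gamma$, one of the derivatives $(K\circ\gamma)^{(i)}(0)$, $0\le i\le 2m$, is nonzero. By compactness, this holds for some $m$ unless $K$ vanishes to infinite order along some geodesic at some point. The zeros of $K$ need not be isolated.

**Theorem 1.** *Let $g$ be a smooth metric on $S^2$ with $K\ge0$, and let $X$ be its Weyl embedding.*

*(a) If $K$ has type at most $2m$, then $X\in C^{2,1/m}$.*

*(b) If $g$ is real analytic, then $X\in C^{2,\alpha}$ for some $\alpha>0$.*

*(c) Suppose that for each zero $P$ of $K$ there are an integer $n\ge1$ and constants $c,C>0$ such that*
$$c\,d(\cdot,P)^{4n-2}\le K\le C\,d(\cdot,P)^{2n}\quad\text{near }P.$$
*Then $X\in C^{2,1}$.*

The theorem of Li–Su is the case $m=1$ of (a), and also the case $n=1$ of (c). Our proof does not use the regularity theorems of [DS], [GS] or [LS].

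**Theorem 2.** *For each $m\ge2$ there is a real-analytic metric on $S^2$, with $K>0$ except at one point and $K$ of type at most $2m$, that has no $C^{2,\alpha}$ isometric immersion in $\mathbb R^3$ for any $\alpha>1/m$.*

**Theorem 3.** *There is a $C^\infty$ metric on $S^2$, with $K>0$ except at one point, that has no $C^2$ isometric immersion in $\mathbb R^3$.*

Thus (a) is sharp, the exponent in (b) cannot be uniform, and the $C^{1,1}$ theorem of Guan–Li and Hong–Zuily cannot be improved to $C^2$ even for smooth metrics.

**Method.** The main new tool is Lemma 3.1, a lower bound for a second derivative that survives the degeneration of $K$. Its proof is a two-point maximum principle in the spirit of Korevaar [K] and Ishii–Lions [IL], applied after the partial Legendre transform used in [DS, GS]. We also adapt Pogorelov's interior estimate, Bernstein's method and Caffarelli's geometry of sections [C]. The counterexamples come from a connectedness argument in a one-parameter family of metrics.

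## 2. Preliminaries

We use the following published results.

- **(F1)** A smooth metric on $S^2$ with $K>0$ has a smooth isometric embedding onto a convex surface [N1, P1].
- **(F2)** The second fundamental form of this embedding satisfies $|\mathrm{II}|\le M$, where $M$ depends only on upper bounds for the diameter and for $\|K\|_{C^2}$ [GL, HZ].
- **(F3)** An intrinsic isometry between closed convex surfaces extends to an isometry of $\mathbb R^3$ [P1, Ch. III].
- **(F4)** A $C^2$ solution of a smooth nonlinear elliptic equation in the plane is smooth [N2]. Applied to the Darboux equation, this shows that a $C^2$ isometric immersion of a smooth metric is smooth where $K>0$.

We also use John's lemma and Alexandrov's maximum principle [G].

**Approximation.** As in [GL], choose $\varphi$ with $-\Delta_g\varphi>0$ on $\{K=0\}$ and put $g_\varepsilon=e^{2\varepsilon\varphi}g$. Its curvature $e^{-2\varepsilon\varphi}(K-\varepsilon\Delta_g\varphi)$ is positive for small $\varepsilon>0$. For Theorem 1(b) we take $\varphi$ analytic. Otherwise we take $-\Delta_g\varphi=1$ near $\{K=0\}$. By (F1)–(F3), the suitably positioned embeddings $X_\varepsilon$ converge to $X$ in $C^1$.

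Through Section 5 we work with $X_\varepsilon$ and drop the index, unless stated otherwise. The positive constants $c,C$ do not depend on $\varepsilon$ or on the points and sections considered. We write $A\approx B$ for $cB\le A\le CB$.

**Graphs.** By (F2) and Blaschke's rolling theorem, near any point $Q$ the surface is the graph of a convex function $u(z)$, $z=(x,y)$, over a disc $B_{r_0}$ of fixed radius in the tangent plane. We have
$$0\le u\le C|z|^2,\qquad |Du|\le\tfrac12,\qquad |D^2u|\le C .$$
If $k(z)$ is the curvature at the point above $z$, then
$$\det D^2u=f:=kG,\qquad G=(1+|Du|^2)^2 .$$

The *sections* of $u$ are
$$S_h(z_0)=\{z:u(z)<u(z_0)+Du(z_0)\cdot(z-z_0)+h\},\qquad S_h=S_h(0).$$
A section is *small* if it lies in $B_{\ell_0}$, where $\ell_0\ll r_0$ is a sufficiently small constant.

Let $S'$ be an open convex subset of $S_h(z_0)$. Let $E$ be its John ellipse, so that $E\subset S'\subset 2E$, with dilations taken about the centre of $E$. Then
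$$\frac1{|E|}\int_{E/2}f\le \frac{Ch^2}{|S'|^2}.\tag{2.1}$$
To see this, subtract the tangent plane and map $E$ to the unit disc. The gradient is then at most $2h$ on the disc of radius $\frac12$, and the integral of the Hessian determinant is the area of the gradient image.

**Derivatives of $k$.** Since $K\geq0$, Taylor's formula gives $|\nabla K|^2\le CK$. In particular $\sqrt k$ is uniformly Lipschitz. The lift to the surface of a line $x=\mathrm{const}$ has covariant acceleration $u_{yy}e_3^\top$, where $e_3^\top$ is the tangential part of $e_3$. Hence
$$\begin{gathered}|k_y|\le C|\nabla K|,\qquad |k_{yy}|\le C(|\nabla^2K|+|\nabla K|),\\ |k_{yyy}|\le C\big(|\nabla^3K|+|\nabla^2K|+|\nabla K|(1+|D^3u|)\big).\end{gathered}\tag{2.2}$$
So the condition
$$k+k_y^2/k+|k_{yy}|\le\Lambda\tag{H}$$
always holds with $\Lambda=C$. We will also use smaller values of $\Lambda$.

We have $f_y=k_yG+kG_y$ and $|G_y|\le C$. So if (H) holds on a convex set, then on that set
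$$f\le C\Lambda,\qquad |f_y|\le C\sqrt{\Lambda f},\qquad |f_{yy}|\le C\Lambda+Cf|Du_{yy}|.\tag{2.3}$$
For two of its points $z_i=(x,y_i)$ on a vertical line, we also have
$$|f_y(z_1)-f_y(z_2)|\le C\Lambda|y_1-y_2|+C\big(f(z_1)+f(z_2)\big).\tag{2.4}$$

**Partial Legendre coordinates.** Put $(s,p)=(x,u_y)$ and $w=y_p=1/u_{yy}$. Subscripts $s,p$ refer to these coordinates, and subscripts $x,y$ to the original ones. One has $(u_x)_s=fw$ and $(u_x)_p=u_{xy}w=-y_s$. Therefore
$$y_{ss}+(fw)_p=0,\qquad w_{ss}+(fw)_{pp}=0.\tag{2.5}$$
Write $\mathcal P=\partial_s^2+f\partial_p^2$ and $\partial v=(v_s,\sqrt f\,v_p)$. From $u_s=u_x+py_s$, $u_p=pw$ and $f_p=wf_y$ we get
$$\mathcal Py=-f_yw^2,\qquad \mathcal Pu=2fw-pf_yw^2.\tag{2.6}$$

## 3. Three a priori estimates

**Lemma 3.1.** *There is $c_0>0$ with the following property. Let $S=S_h(z_0)$ be a small section on which (H) holds. Suppose that its projection to the $x$-axis has length at most $\ell$, that its vertical chords have length at most $b\le c_0$, and that*
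$$\ell\sqrt\Lambda\le c_0\,h/b^2 .$$
*Then, whenever $y>0$ and $z_0+(0,y)\in S$,*
$$u_y(z_0+(0,y))-u_y(z_0)\ge c\,hb^{-2}y .$$
*In particular $u_{yy}(z_0)\ge ch/b^2$.*

*Proof.* Move $z_0$ to the origin, subtract the tangent plane, and replace $u$ by $u(\ell x,by)/h$. This reduces to $h=\ell=b=1$. By (2.3) and (2.4), the new Hessian determinant satisfies
$$|f_y|\le\delta\sqrt f,\qquad |f_y(z_1)-f_y(z_2)|\le\delta\,(|y_1-y_2|+f_1+f_2),\tag{3.1}$$
where $\delta=Cc_0$. An index $i$ denotes evaluation at $z_i$.

For pairs $z_i=(s,y_i)\in\overline S$ with $y_1\ge y_2$, put
$$d=y_1-y_2,\qquad q=p_1-p_2,\qquad E=u_1+u_2+T(p_1^2+p_2^2),\qquad \psi=1+\frac{s^2}{20}.$$
Here $T\ge9$ is an absolute constant chosen below. Let $\omega(q)=q-\frac13q^{3/2}$ for $q\le1$, and $\omega(q)=\frac23$ for $q\geq1$. We claim that
$$\Psi:=\psi d-T\omega(q)-2E^{3/4}\le0 .$$

Suppose that $\Psi$ has a positive maximum. At that point $d>0$ and $2E^{3/4}<\psi d\le 1.05$. So $E<1$, both points are interior, and $0<q\le(2E/T)^{1/2}<1$. We use $(s,p_1,p_2)$ as local coordinates.

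Put $\beta=\frac32E^{-1/4}$, so that $\beta|p_i|\le\frac12E^{1/4}$. The first-order conditions are
$$(\psi-\beta p_1)w_1=T(\omega'+2\beta p_1),\qquad(\psi+\beta p_2)w_2=T(\omega'-2\beta p_2),$$
$$\psi d_s=\beta E_s-\psi'd .$$
The first two give
$$w_i\le4T,\qquad |w_1-w_2|\le C_TE^{1/4}.\tag{3.2}$$

Let $\mathcal Q=\partial_s^2+f_1\partial_{p_1}^2+f_2\partial_{p_2}^2$ and $F=f_1+f_2$. At the maximum,
$$0\ge\mathcal Q\Psi\ge\Big[\psi''d+2\psi'd_s+\tfrac38E^{-5/4}E_s^2\Big]+\tfrac T4q^{-1/2}F+\psi\,\mathcal Qd-\beta\,\mathcal QE .$$
Insert the third first-order condition and complete the square in $E_s$. The bracket is then at least
$$\psi''d-\frac{2\psi'^2}{\psi}d-\frac{6\psi'^2}{\psi^2}E^{3/4}\ \ge\ \Big(\psi''-\frac{5\psi'^2}{\psi}\Big)d\ \ge\ \frac d{20}.$$
By (2.6), (3.1) and (3.2),
$$|\mathcal Qd|\le C_T\delta\,(d+F+\sqrt F E^{1/4}),\qquad \beta\,\mathcal QE\le15\,TE^{-1/4}F+C_T\delta\sqrt FE^{1/4}.$$
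Also $F\le FE^{-1/4}$, and $\sqrt FE^{1/4}\le FE^{-1/4}+E^{3/4}\le FE^{-1/4}+d$. Altogether,
$$0\ge\Big(\frac1{20}-C_T\delta\Big)d+\Big(\frac T4\Big(\frac T2\Big)^{1/4}-15T-C_T\delta\Big)FE^{-1/4}.$$
Choose $T$ large and then $c_0$ small. The right side is then positive, which proves the claim.

Now take $z_2=0$ and $z_1=(0,y)$. Convexity gives $u(z_1)\le yp$, so
$$y\le Tp+2(yp+Tp^2)^{3/4}.$$
Since $0<y\le1$, this forces $p\ge cy$. ∎

**Remark 3.2.** With $\Lambda=C$ and $c_0$ halved, the inequality for $u_y$ also holds for the graph of the limit $X$. To see this, apply the lemma to the sections $S_{h'}(z_0)$ of the approximations, where $h/2<h'<h$. Then let $\varepsilon\to0$ and $h'\to h$.

The next lemma is a version of Pogorelov's interior estimate.

**Lemma 3.3.** *Suppose that (H), $|x|\le\ell$ and $|u_y|\le\rho$ hold on a small section $S_h$. Then*
$$u_{yy}\le C(\rho^2/h+\ell\sqrt\Lambda)\quad\text{on }S_{h/2}.$$

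*Proof.* By (2.5), $\mathcal Pw=-3wf_yw_p-w^3f_{yy}$. Moreover
$$fw^2|Du_{yy}|\le Cf(|w_s|+|w_p|)\le C\sqrt\Lambda\,|\partial w|.$$
Put $\sigma=w\sqrt\Lambda$. Then (2.3) gives $|\mathcal Pw|\le C(\sigma|\partial w|+\sigma^2w)$, and hence
$$\mathcal P(-\log w)\ge\tfrac12|\partial\log w|^2-C\sigma^2 .$$

Put $\vartheta=p^2/\rho^2+s^2/\ell^2$ and $J=f/\rho^2+1/\ell^2$. Then $\mathcal P\vartheta=2J$ and $|\partial\vartheta|^2\le4J$. The function $-\log w+8\log(h-u)+\vartheta$ has an interior maximum. At that point
$$8|\partial\log(h-u)|^2=\tfrac18|\partial\log w-\partial\vartheta|^2\le\tfrac14|\partial\log w|^2+J .$$
So the second-order condition gives $J\le C\sigma^2+8\,\mathcal Pu/(h-u)$.

By (2.6), $\mathcal Pu\le2fw+C\rho\sigma w\sqrt f$. With $R=\rho^2w/(h-u)$ we obtain
$$\frac f{\rho^2}+\frac1{\ell^2}\le C\Lambda w^2+C\frac f{\rho^2}(R+R^2).$$
Thus either $\ell^2\Lambda w^2\ge c$ or $R\ge c$. In both cases $(h-u)u_{yy}\le C(\rho^2+h\ell\sqrt\Lambda)$ at the maximum point. Since $0\le\vartheta\le 2$, it follows that
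$$(h-u)^8u_{yy}\le Ch^7(\rho^2+h\ell\sqrt\Lambda)\quad\text{on }S_h.\qquad∎$$

**Lemma 3.4.** *Let $A\ge1$, $\lambda>0$ and $\mathsf D=|u_{yyy}(0)|$. Suppose that on a small section $S_h$ we have (H), $|x|\le\ell\le1$, and*
$$\lambda/A\le u_{yy}\le|D^2u|\le A\lambda,\qquad|D^3u|\le A\mathsf D,\qquad|k_{yyy}|\le A\Lambda(\mathsf D+1/\ell).$$
*If $\ell\sqrt\Lambda\le c_A\lambda$, then $\mathsf D\le C_A(\lambda^{3/2}h^{-1/2}+\lambda/\ell)$.*

*Proof.* In this proof constants may depend on $A$. We may assume $\mathsf D\ge\lambda/\ell$. Note that $\lambda\le C$. Put
$$\sigma=\sqrt\Lambda/\lambda,\qquad W=\lambda w,\qquad \tau=|W_p(0)|,\qquad V=W_p/\tau .$$
We have $w_p=-w^3u_{yyy}$ and $w_s=-w^2(u_{xyy}+y_su_{yyy})$. Therefore
$$W\approx1,\quad\tau\approx\mathsf D/\lambda^2\ge c,\quad|V|+|y_s|\le C,\quad|w_s|\le C\tau,\quad f\le C\sqrt f\le C\sigma\lambda .$$

The derivatives of $k$ satisfy
$$|k_p|=|wk_y|\le C\sigma\sqrt f,\qquad|k_{pp}|=|w^2k_{yy}+w_pk_y|\le C(\sigma^2+\sigma\tau\sqrt f),$$
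$$|k_{ppp}|=|w^3k_{yyy}+3ww_pk_{yy}+w_{pp}k_y|\le C\tau(\sigma^2+\sigma|\partial V|).$$
The function $G$ is a polynomial in $u_x$ and $p$. The first three $p$-derivatives of $u_x$ are $-y_s$, $-w_s$ and $-\tau V_s/\lambda$. Hence
$$|G_p|\le C,\qquad |G_{pp}|\le C\tau,\qquad |G_{ppp}|\le C\tau(1+|V_s|/\lambda).$$
By the Leibniz rule, $f_p,f_{pp},f_{ppp}$ obey the same bounds as $k_p,k_{pp},k_{ppp}$.

Equation (2.5) and its $p$-derivative now give
$$|\mathcal PW|=|2\tau f_pV+f_{pp}W|\le C(\sigma^2+\sigma\tau\sqrt f),$$
$$|\mathcal PV|=|3f_pV_p+3f_{pp}V+f_{ppp}W/\tau|\le C(\sigma^2+\sigma\tau\sqrt f+\sigma|\partial V|).$$
On each vertical chord $u_y$ has a zero. Integrating from that zero gives $p^2\le2A\lambda h$. So (2.6) yields
$$\mathcal Pu/h\le C\big(\sigma^2+f/(\lambda h)\big).$$

Consider
$$\Psi=V^2+\kappa(W^2+s^2/\ell^2)-Nu/h .$$
Choose the constant $\kappa>0$ so that the middle term is at most $\frac12$. Choose the constant $N$ so that $\Psi<0$ on $\partial S_h$. Since $\Psi(0)\ge1$, there is an interior maximum, and $V^2\ge\frac12$ there. At that point
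$$\begin{aligned}0\ge\mathcal P\Psi&\ge2|\partial V|^2+\kappa f\tau^2+\frac{2\kappa}{\ell^2}-C\Big(\sigma^2+\sigma\tau\sqrt f+\sigma|\partial V|+\frac f{\lambda h}\Big)\\&\ge f\Big(\frac\kappa2\tau^2-\frac C{\lambda h}\Big)+\frac{2\kappa}{\ell^2}-C\sigma^2 .\end{aligned}$$
If $\sigma\ell\le c_A$ with $c_A$ small, we conclude that $\tau^2\le C/(\lambda h)$. This is the desired bound. ∎

## 4. The shape of sections

Assume one of the hypotheses of Theorem 1. Note that hypothesis (c) implies that $K$ has finite type.

**Lemma 4.1.** *For every sufficiently short geodesic $\gamma:[0,1]\to S^2$, of length $L$,*
$$\max_{[0,1]}K\circ\gamma\le C\int_0^{1/8}K(\gamma(t))\,dt .$$
*In case (a), we also have $\max K\circ\gamma\ge cL^{2m}$.*

*Proof.* For a unit vector $v$, let $a_i(v)=\nabla^iK(v,\dots,v)$. We first show that for some $N$, uniformly in $\varepsilon$,
$$|a_{N+1}|\le C\sum_{i\le N}|a_i| .\tag{4.1}$$
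For type at most $2m$, take $N=2m$. The sum is then bounded below by compactness.

In the analytic case we use Bautin's Noetherian argument. The $a_i$ are analytic in $(\varepsilon,v)$, including at $\varepsilon=0$, and the ring of analytic germs is Noetherian. So near each point there is a relation $a_{N+1}=\sum_{i\le N}c_ia_i$ with analytic $c_i$. Differentiating along the geodesic flow gives such a relation for every larger $N$. Compactness now gives (4.1).

Let $a$ be the value of $\sum_{i\le N}|a_i|$ at the initial direction of $\gamma$. By (4.1), Gronwall's inequality and Taylor's formula,
$$K(\gamma(t))=\Pi(t)+O(aL^{N+1}),$$
where $\Pi$ is a polynomial of degree at most $N$ with $\max_{[0,1]}|\Pi|\ge caL^N$. Both assertions follow from the equivalence of norms on such polynomials. ∎

**Lemma 4.2.** *Let $S=S_h(z_0)$ be small. Write $S=\{v<0\}$, where $u-v$ is affine and $\min v=-h$. Then*
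$$\max_{\overline S}k\le Ch^2/|S|^2 .\tag{4.2}$$
*Moreover, if $v(z)\le-\theta h$ with $\theta>0$, then*
$$z+c\theta^2(z'-z'')\in S\qquad\text{for all }z',z''\in S.\tag{4.3}$$

*Proof.* Let $k$ attain its maximum over $\overline S$ at $z^*$, and let $z'\in S$. Let $\gamma=(\zeta,u\circ\zeta)$ be a shortest geodesic, parametrized on $[0,1]$, from the point above $z'$ to the point above $z^*$. It stays in the graph because $\ell_0\ll r_0$.

Its acceleration is normal to the surface, so $\gamma''=\beta\,(-Du,1)$ with $\beta\ge0$. Therefore
$$(v\circ\zeta)''=\beta\,\big(1+Du(z_0)\cdot Du(\zeta)\big)\ge|\zeta''| .$$
Put $z_t=(1-t)z'+tz^*$. Integrating against the Green function of $[0,1]$ gives
$$|\zeta(t)-z_t|\le(1-t)v(z')+tv(z^*)-v(\zeta(t))\le h .$$
Since $\sqrt k$ is Lipschitz, Lemma 4.1 yields
$$k(z^*)\le C\int_0^{1/8}k(z_t)\,dt+Ch^2 .$$

Average this over $z'\in E/4$, where $E$ is the John ellipse of $S$. For $t\le\frac18$, the map $z'\mapsto z_t$ sends $E/4$ into $E/2$ and has Jacobian at least $\frac12$. So (2.1) gives (4.2).

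Now map $E$ to the unit disc. By (4.2), the integral of $\det D^2v$ over the normalized section is at most $Ch^2$. Alexandrov's maximum principle then gives $v(z)^2\le Ch^2\operatorname{dist}(z,\partial S)$ in these coordinates. This implies (4.3). ∎

We draw three consequences, following Caffarelli [C].

**(i) The limit surface $X(S^2)$ contains no segment.** Otherwise a support plane meets it in a convex set $F$ with more than one point. Put the origin at an exposed point of $F$. Choose an affine function $L$ with $L(0)>0$ and $F\cap\{L\ge0\}\subset B_{\ell_0/2}$. Choose also $z_1\in F\setminus\{0\}$ with $L(z_1)>0$.

For small $\tau>0$, and then small $\varepsilon$, the set $\{u_\varepsilon<\tau L\}$ is a small section containing $0$ and $z_1$. Its height is at most $\tau\sup_{B_{r_0}}L$. So (4.3) applies at $z=0$ with $\theta$ independent of $\tau$ and $\varepsilon$. Hence the section contains $-c'z_1$ for a fixed $c'>0$. Letting $\varepsilon\to0$ and then $\tau\to0$ gives $-c'z_1\in F$, contradicting the choice of origin.

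By compactness, there is therefore $h_0>0$ such that $S_{h_0}(z)$ is small for all $Q$, all $z\in S_{h_0}$ and all small $\varepsilon$.

**(ii) Gradient bound and engulfing.** Convexity and (4.3) with $\theta=\frac12$ give
$$|(Du(z)-Du(z_0))\cdot(z'-z'')|\le Ch\qquad\text{for }z\in S_{h/2}(z_0),\ \ z',z''\in S_h(z_0).\tag{4.4}$$
Hence there is $C_1\ge2$ such that $z\in S_t(z_0)$ implies $S_t(z_0)\subset S_{C_1t}(z)$, provided $S_{2t}(z_0)$ is small. In particular $z_0\in S_{C_1t}(z)$, so we can apply the same inclusion with $z$ and $z_0$ exchanged. With $c_1=C_1^{-2}$ we obtain
$$z\in S_{c_1h},\ \ h\le h_0\quad\Longrightarrow\quad S_{c_1h}(z)\subset S_h.\tag{4.5}$$

**(iii) Decay of diameters.** By (4.3), $\operatorname{diam}S_h\ge(1+c)\operatorname{diam}S_{h/2}$. So there is an integer $j_0\geq1$ with
$$(\operatorname{diam}S_h)^{j_0}\le C\sqrt h\qquad\text{for }h\le h_0.\tag{4.6}$$

## 5. Proof of Theorem 1

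Let $j=m$ in case (a), $j=j_0$ in case (b), and $j=1$ in case (c). We prove the uniform estimate
$$|\mathrm{II}|^{\,j-1}|\nabla\mathrm{II}|\le C.\tag{5.1}$$
It shows that the tensor $|\mathrm{II}|^{j-1}\mathrm{II}$ is uniformly Lipschitz, so $\mathrm{II}$ is bounded in $C^{0,1/j}$. Since $\nabla^2X_\varepsilon=\mathrm{II}\,\nu$, the embeddings $X_\varepsilon$ are bounded in $C^{2,1/j}$. The theorem follows.

Let $Q$ maximize the left side of (5.1), and use the graph over the tangent plane at $Q$. Put $\lambda=|\mathrm{II}(Q)|=|D^2u(0)|>0$. Note that $\nabla\mathrm{II}(Q)=D^3u(0)$. We may assume $|D^3u(0)|\ge1$.

**Choice of scale.** For $h\le h_0$, let $\ell$ be the diameter of $S_h$ and $b$ its minimal width. Put $\mu=\max_{\overline{S_h}}k$ and
$$\Lambda=C\sup\big(K+|\nabla K|^2/K+|\nabla^2K|+\ell|\nabla^3K|\big),$$
where the supremum is over the part of the surface above $S_h$. For a suitable $C$, condition (H) holds on $S_h$ for every choice of the $y$-direction. Also $\Lambda$ is uniformly bounded, and $b\ge c\sqrt h$.

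Let $\delta>0$ be a small constant. Choose the largest $h\le h_0$ for which
$$\ell\sqrt\Lambda\le\delta\lambda .$$
Either equality holds or $h=h_0$.

**Second derivatives.** By (4.4), $|Du|\le Ch/b$ on $S_{h/2}$. Applying Lemma 3.3 in every direction gives
$$|D^2u|\le C(h/b^2+\delta\lambda)\quad\text{on }S_{h/4}.$$
Evaluating at the origin shows that $\lambda\le Ch/b^2$ if $\delta$ is small.

Let $e$ be a unit vector within angle $\pi/3$ of the direction of minimal width. The chords of $S_h$ parallel to $e$ have length at most $2b$. Also $\ell\sqrt\Lambda\le C\delta h/b^2$. So by (4.5), Lemma 3.1 applies to $S_{c_1h}(z)$ for every $z\in S_{c_1h}$, and gives $u_{ee}(z)\ge ch/b^2$. Hence, with constants independent of the small number $\delta$,
$$\lambda\approx h/b^2,\qquad c\lambda\le u_{ee}\le|D^2u|\le C\lambda\quad\text{on }S_{c_1h}.\tag{5.2}$$

**Third derivatives.** By (5.2) and the choice of $Q$, on $S_{c_1h}$ we have
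$$|D^3u|\le C(1+|\nabla\mathrm{II}|)\le C|D^3u(0)|.$$
A cubic form is determined by its values on an arc of directions. So we can choose $e$ as above with $|u_{eee}(0)|\ge c|D^3u(0)|$. Take $e$ as the $y$-direction.

By (2.2) and (5.2), the hypotheses of Lemma 3.4 hold on $S_{c_1h}$ with $A$ independent of $\delta$. Fix $\delta\le c_A$. Then
$$|\nabla\mathrm{II}(Q)|\le C\lambda/b.\tag{5.3}$$
If $h=h_0$, then $b\ge c$ and (5.1) follows.

Otherwise $\lambda=\ell\sqrt\Lambda/\delta\le C\ell$. Since $|S_h|\ge cb\ell$, inequality (4.2) gives $b\ell\sqrt\mu\le Ch\le C\lambda b^2$. So (5.3) implies
$$|\nabla\mathrm{II}(Q)|\le\frac{C\lambda^2}{\ell\sqrt\mu}\le\frac{C\ell\Lambda}{\sqrt\mu}.\tag{5.4}$$

**Case (a).** The height $u$ is convex along geodesics. So the geodesic joining the points above the ends of a diameter of $S_h$ stays above $\overline{S_h}$. Lemma 4.1 gives $\mu\ge c\ell^{2m}$. By (5.4),
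$$\lambda^{m-1}|\nabla\mathrm{II}(Q)|\le C\ell^{m-1}\ell^{1-m}=C.$$

**Case (b).** By (4.6), $b\ge c\sqrt h\ge c\ell^{j}\ge c\lambda^{j}$. So (5.3) gives (5.1).

**Case (c).** If $Q$ is outside a fixed small neighbourhood of the zeros, then $\mu\ge c$ and (5.4) suffices. Otherwise $Q$ is near a zero $P$.

For the moment let $K$ denote the curvature of $g$ itself, and put $d=d(\cdot,P)$. Taylor's formula gives $|\nabla^iK|\le Cd^{\max(2n-i,0)}$ for $i\le3$. It follows that
$$0\le K-t|\nabla K|+Cd^{2n-2}t^2\qquad\text{for }0\le t\le d.$$
Taking $t=c\sqrt K/d^{n-1}$ gives $|\nabla K|^2\le Cd^{2n-2}K$.

Near $P$ the curvature of $g_\varepsilon$ is $e^{-2\varepsilon\varphi}(K+\varepsilon)$. Let $R$ be the maximum of $d$ above $\overline{S_h}$. Then
$$\ell\le CR,\qquad\Lambda\le C(R^{2n-2}+\varepsilon),\qquad\mu\ge c(R^{4n-2}+\varepsilon).$$
Thus $\ell^2\Lambda^2\le C\mu$, and (5.4) gives (5.1). ∎

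## 6. A family of metrics and the proof of Theorem 2

For Theorem 2 put $\phi(x)=x^{2m}$. For Theorem 3 put $\phi(0)=0$ and
$$\phi(x)=\exp(-x^{-1/5})\quad(x>0),\qquad\phi(x)=\exp(-|x|^{-5})\quad(x<0).$$

**Two smooth surfaces.** Let $\Phi''=\phi$ and $\Phi(0)=\Phi'(0)=0$. Define
$$F_0=\tfrac12(1+x^2)y^2+\Phi(x),\qquad F_1=\tfrac12x^2+\tfrac1{12}y^4+\tfrac12\phi(x)y^2 .$$
Their Hessian determinants are
$$(1+x^2)\phi+(1-3x^2)y^2\qquad\text{and}\qquad(1+\tfrac12\phi''y^2)(y^2+\phi)-\phi'^2y^2 .$$
Both are $\approx y^2+\phi(x)$ on a small closed disc of radius $2r$, and both functions are convex there.

Choose a smooth convex function $\chi$ on $[0,\infty)$ with $\chi(4r^2)>2r$, as follows. For Theorem 2 take $\chi(t)=At^{m+2}$ with $A$ large. For Theorem 3 take $\chi=0$ on $[0,r^2]$ and $\chi'>0$ beyond. In the ball of radius $2r$ in $\mathbb R^3$, the equation
$$x_3=F_i(x,y)+\chi(x^2+y^2+x_3^2)$$
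defines a smooth closed convex surface $\Sigma_i$, symmetric under $y\mapsto-y$. It is analytic in the first case.

Near the origin $\Sigma_i$ is the graph of $F_i+O(|z|^{2m+4})$ in the first case, and of $F_i$ in the second. So its curvature is $\approx y^2+\phi(x)$ there. The curvature is positive at every point other than the origin. Indeed, the defining function has positive definite Hessian where $\chi'>0$, and elsewhere the surface is the graph of $F_i$.

**Joining their metrics.** Uniformize each $\Sigma_i$ by the Riemann sphere, with coordinate $\xi+\mathrm i\eta$ and round metric $g_*$. We can arrange that:

- the symmetry becomes $\eta\mapsto-\eta$;
- the origin corresponds to $P=\{\xi=\eta=0\}$;
- $\partial_\xi$ points in the positive $x$-direction at $P$.

Write the two metrics as $e^{2\psi_i}g_*$. For $0\le t\le1$ put
$$\psi_t=(1-t)\psi_0+t\psi_1,\qquad g_t=e^{2\psi_t}g_* .$$
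The curvatures satisfy $K_te^{2\psi_t}=(1-t)K_0e^{2\psi_0}+tK_1e^{2\psi_1}$. Hence $K_t>0$ off $P$, and near $P$
$$K_t=a_t(\xi)+\eta^2\kappa_t(\xi,\eta),\qquad\kappa_t\text{ smooth and positive}.\tag{6.1}$$
In the first case $g_t$ is analytic and $a_t\approx\xi^{2m}$, so $K_t$ has type at most $2m$.

Normalize the Weyl embedding $X_t$ so that $X_t(P)=0$, the surface lies in $\{x_3\ge0\}$, and $\partial_\xi,\partial_\eta$ map at $P$ to positive multiples of $e_1,e_2$. Let $u_t$ be its graph function. By (F2) and (F3), $u_t$ is even in $y$ and depends continuously on $t$ in $C^1$.

The coordinates $\xi,\eta$ are uniformly $C^{1,1}$ functions of $(x,y)$, respectively even and odd in $y$. So $|\eta|\approx|y|$, $\xi(x,0)/x\approx1$ and $\xi(x,y)=\xi(x,0)+O(y^2)$. Since $a_t'(0)=0$, formula (6.1) gives
$$f(x,y)\approx y^2+f(x,0)\tag{6.2}$$
near the origin, uniformly in $t$.

**Every $C^2$ isometric immersion of $g_t$ is congruent to $X_t$.** This is Hadamard's argument. The Gauss map $\nu$ of such an immersion has Jacobian $K_t$ and degree one. So for $e\ne\pm\nu(P)$, the height function in direction $e$ has exactly two critical points, its maximum and its minimum. By density, every tangent plane supports the image. The immersion is therefore a covering of the boundary of its convex hull, and hence an embedding. Now apply (F3).

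**From now on assume that every $X_t$ is $C^2$.** In the first case this follows from Theorem 1(a). In the second case we will derive a contradiction.

Since $D^2u_t>0$ off the origin, the sections $S_h$ shrink to the origin as $h\to0$, uniformly in $t$. Let $h$ be small, and let $S'$ be $S_h$ or $S_h\cap\{x<0\}$. Let $\ell$ and $b$ be the lengths of its projections to the $x$- and $y$-axes. By symmetry, $|S'|\ge b\ell/2$. Since $f\ge cy^2$, inequality (2.1) gives
$$b^2\ell\le Ch.\tag{6.3}$$

Define
$$T_x=\{t:\partial_x^2u_t(0)>0\},\qquad T_y=\{t:\partial_y^2u_t(0)>0\}.$$
The matrix $D^2u_t(0)$ is diagonal and singular, so these sets are disjoint. By construction, $0\in T_y$ and $1\in T_x$.

**Lemma 6.1.** *The sets $T_x$ and $T_y$ are open in $[0,1]$.*

*Proof.* Let $t\in T_y$, so that $\partial_y^2u_t\ge\lambda>0$ near the origin. For small $h$, the vertical chords of $S_h$ have length at most $b=\sqrt{8h/\lambda}$. The ratio $h/b^2$ is constant, while the diameter of $S_h$ tends to zero with $h$.

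Fix $h$ sufficiently small. For $t'$ near $t$, the section $S_{h/2}$ of $u_{t'}$ lies in the section $S_h$ of $u_t$. Remark 3.2 then gives $t'\in T_y$. The proof for $T_x$ is the same. ∎

**Proof of Theorem 2.** Since $[0,1]$ is connected, some $t$ lies in neither $T_x$ nor $T_y$. Put $u=u_t$. Then $D^2u(0)=0$. For small $h$, let $\ell$ and $b$ be the lengths of the projections of $S_h$.

We apply Lemma 3.1 with $x$ and $y$ exchanged, using approximations $g_\varepsilon$ of $g_t$ that are even in $\eta$. Their curvatures $K$ satisfy
$$K\approx\xi^{2m}+\eta^2+\varepsilon,\qquad|K_\eta|+|K_{\xi\eta}|\le C|\eta|,$$
$$|\partial_\xi^iK|\le C(|\xi|^{2m-i}+\eta^2+\varepsilon)\qquad(i=1,2).$$
On their graphs, with $\mathbf t=(1,0,u_x)$, we have
$$\eta_{xx}=\nabla^2\eta(\mathbf t,\mathbf t)+u_{xx}\,d\eta(e_3^\top).$$
The three functions $\eta_x$, $\nabla^2\eta(\mathbf t,\mathbf t)$ and $d\eta(e_3^\top)$ are uniformly Lipschitz and odd in $y$. Hence $|\eta_x|+|\eta_{xx}|\le C|y|$. The chain rule now gives
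$$k+k_x^2/k+|k_{xx}|\le C(x^{2m-2}+y^2+\varepsilon).$$

For small $\varepsilon$, the section of height $h/2$ of the approximation lies in $S_h$. On it we may take $\Lambda=C(\ell^{2m-2}+b^2)$. If $b\sqrt\Lambda\le c_0h/(2\ell^2)$, then Lemma 3.1 and the limit $\varepsilon\to0$ would give $u_{xx}(0)>0$. This is false, so
$$h\le Cb\ell^2(\ell^{m-1}+b).$$

Together with (6.3), this gives $b\le C\ell^m+C\ell b$. Hence $b\le C\ell^m$ for small $h$. Using (6.3) again, $h\ge cb^{2+1/m}$. Taking $h=u(0,y)$, so that $b\geq|y|$, we obtain
$$u(0,y)\ge c|y|^{2+1/m}\qquad\text{for small }y.$$
Since $u$, $Du$ and $D^2u$ vanish at the origin, $u\notin C^{2,\alpha}$ for $\alpha>1/m$. So $g_t$ has no $C^{2,\alpha}$ isometric immersion. ∎

## 7. Proof of Theorem 3

We use the second choice of $\phi$ and continue to assume that every $X_t$ is $C^2$. We will show that $T_y$ is closed. This is impossible, because $T_y$ is open, contains $0$ and does not contain $1$. Hence some $X_t$ is not $C^2$, and the corresponding $g_t$ proves the theorem.

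For a suitable $c_2>0$, put $\beta(r)=\exp(-c_2r^{-5})$. By the construction of $g_t$, for small $r>0$ and uniformly in $t$,
$$f(-r,0)\le\beta(r)^2,\qquad f(r,0)\ge\exp(-Cr^{-1/5}).\tag{7.1}$$
Write $u=u_t$ and $U(x)=u(x,0)$. By symmetry, $u(x,y)\ge U(x)$, and $U''u_{yy}=f$ on the $x$-axis.

**Step 1.** *There is $r_1>0$, independent of $t$, such that every $t\in T_y$ satisfies*
$$U(-r)\le\beta(r)\qquad\text{for }0<r\le r_1.\tag{7.2}$$

Suppose that $h:=U(-r)\ge\beta(r)$. Let $S'=S_h\cap\{x<0\}$. Its projection to the $x$-axis is $(-r,0)$. Let $b$ be the length of its projection to the $y$-axis. By (6.2), (7.1) and (6.3),
$$f\le C(b^2+h^2)\le Ch^2/(rb)^2\quad\text{on }S'.$$
The function
$$v=h+Ah\sqrt{1+x/r}\,\big(y^2/b^2-4\big)$$
is convex on $S'$, with $\det D^2v\ge A^2h^2/(2r^2b^2)$. For a large constant $A$, this exceeds $f$.

We have $v\le h$ on $\overline{S'}$, and $v\le0$ where $x=0$. So $v\le u$ on $\partial S'$, and by comparison $v\le u$ in $S'$. With $\theta=1-(8A)^{-2}$, we get
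$$U(-\theta r)\ge h/2\ge\beta(r)/2\ge\beta(\theta r),$$
provided $r_1$ is small.

Iterating gives $U(-\theta^ir)\ge2^{-i}h$ for all $i$. But if $t\in T_y$, then $U''=f/u_{yy}$ vanishes to infinite order as $x\uparrow0$, and so does $U$. This contradiction proves (7.2).

Condition (7.2) is closed in $t$. It remains to show that it implies $t\in T_y$. Fix $t$ satisfying (7.2). From now on constants may depend on $t$.

**Step 2.** *Let $(x,y)$ be close to the origin with $y>0$. Put $p=u_y(x,y)$ and $\tau=\log(1/p)$. If $x\ge-\tau^{-3/2}$, then*
$$y\le Cp\,\tau^{1/5}.\tag{7.3}$$

By (7.2), the projection of $S_h$ to the $x$-axis has length at least $c(\log\frac1h)^{-1/5}$. So (6.3) gives
$$y^2\le Ch\big(\log\tfrac1h\big)^{1/5}\quad\text{on }\overline{S_h}.\tag{7.4}$$
We have $u(x,y)\le U(x)+yp$ by convexity, and $yp\ge cp^2$ because $p\le Cy$. If $U(x)\le yp$, then (7.4) with $h=2yp$ gives (7.3).

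Suppose instead that $U(x)>yp$. Then $x>0$, because (7.2) gives $U\le\exp(-c_2\tau^{15/2})<cp^2$ on $[-\tau^{-3/2},0]$. Write $U'(x)=e^{-\sigma}$. The number $\sigma$ is large, and $\sigma\le3\tau$ because $U'(x)\ge U(x)\ge cp^2$.

Put $h=e^{-\sigma}/\sigma$ and $S=S_h((x,0))$. Since $U(x)\le xU'(x)$,
$$S\subset\{(x',y'):u(x',y')<e^{-\sigma}(x'+1/\sigma)\}.$$
The set on the right is convex, contains the origin, and lies in $\{x'>-1/\sigma\}$. It misses the line $x'=1/\sigma$. Indeed, $U''\ge cf$ and (7.1) give
$$U(1/\sigma)\ge\exp(-C\sigma^{1/5})>2h.$$
Hence $S\subset S_{2h}\cap\{|x'|<1/\sigma\}$.

By (7.4), Remark 3.2 applies to $S$ with $\ell=2/\sigma$ and $b^2=Ch\sigma^{1/5}$. The point $(x,y)$ lies in $S$, since
$$u(x,y)-U(x)\le yp<U(x)\le xe^{-\sigma}<h .$$
Therefore $p\ge c\sigma^{-1/5}y$, which proves (7.3).

**Step 3.** *On the line $x=0$ the factor $\tau^{1/5}$ can be removed.*

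The map $(x,y)\mapsto(s,p)$ is a homeomorphism near the origin. By (F4) it is a smooth diffeomorphism off the origin. There we have $\mathcal Py=-f_yw^2$ and $|f_y|\le C\sqrt f$.

Let $\tau=\log(1/p)$ as before, and let $\tau_0$ be large. Define
$$\Omega=\{(s,p):0<p<e^{-\tau_0},\ |s|<\tau^{-3/2}\},$$
$$B(s,\tau)=\tau_0^{1/4}-\tau^{-1/2}+\tau^{-1}\Theta(\tau^4s),\qquad\Theta(v)=\big(1+(v-3)^2\big)^{1/4}.$$
The function $\Theta$ satisfies
$$|v\Theta'|+|v^2\Theta''|\le C\Theta,\qquad4v\Theta'-\Theta\ge\tfrac12\Theta-C,$$
$$\Theta''\le-c|v-3|^{-3/2}\quad\text{for }v\le1.$$
In $\Omega$ we have $|\tau^4s|\le\tau^{5/2}$. So the following hold in $\Omega$ for large $\tau_0$, with constants independent of $\tau_0$:
$$|B|+|B_\tau|\le C\tau^{1/4},$$
$$B_\tau-B_{\tau\tau}\ge\tfrac12\tau^{-3/2}+\tau^{-2}\big(\tfrac12\Theta-C\big)-C\tau^{-3}\Theta\ge\tfrac14\tau^{-3/2},$$
$$B_{ss}\le C\tau^7,\qquad\text{and}\qquad B_{ss}\le-c\tau^{13/4}\ \text{ if }s\le\tau^{-4}.$$

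We claim that $y\le pB$ in $\Omega$. On $\partial\Omega\setminus\{0\}$ we have $B\ge\frac12\tau^{1/4}$, so the inequality holds there by (7.3). Both sides tend to zero at the origin.

Suppose that $y-pB$ has a positive interior maximum. At that point
$$w=(pB)_p=B-B_\tau\le C\tau^{1/4}.$$
Since $(pB)_{pp}=-(B_\tau-B_{\tau\tau})/p$, we get
$$-C\sqrt f\,\tau^{1/2}\le\mathcal Py\le\mathcal P(pB)\le pB_{ss}-\frac f{4p}\tau^{-3/2}.$$
Young's inequality then gives
$$\frac f{8p^2}\,\tau^{-3/2}\le B_{ss}+C\tau^{5/2}.\tag{7.5}$$

If $s\le\tau^{-4}$, the right side of (7.5) is negative, which is impossible.

If $s\ge\tau^{-4}$, then (6.2) and (7.1) give $f\ge\exp(-C\tau^{4/5})\ge p$. The left side of (7.5) is then at least $\frac18e^\tau\tau^{-3/2}$, while the right side is at most $C\tau^7$. This is also impossible for large $\tau_0$. The claim follows.

Since $B(0,\tau)$ is bounded, the claim gives $u_y(0,y)\ge cy$ for small $y>0$. Hence $t\in T_y$. Thus $T_y$ is closed, which is the required contradiction. ∎
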